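\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{ass}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]

\begin{document}

\title{Comparison Inequalities for Intrinsic Volumes of Any Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the comparison inequalities of Sudakov--Fernique, \v{S}id\'ak and Slepian to intrinsic volumes of every order. This solves the isodiametric problem for simplices: in every dimension, the regular simplex is the unique maximizer of each intrinsic volume among simplices of given diameter. More generally, we show that (a) no contraction of a finite set, or of any of its subsets, increases the $k$th intrinsic volume of the convex hull if and only if any $k+1$ of its points span a nonobtuse simplex, and (b) every intrinsic volume of $\conv\{\pm x_1,\dots,\pm x_N\}$ is largest, for given lengths, when the vectors are orthogonal. The second result interpolates between the inequalities of \v{S}id\'ak and Hadamard. We also obtain sharp bounds for convex hulls of Gaussian processes, absorption probabilities, and chi-bar-squared distributions.
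\end{abstract}

\maketitle

\section{Introduction}

We consider the convex hull of finitely many points $x_i$ in a Euclidean space, and ask how its size depends on the distances and angles between them. Size is measured by the intrinsic volumes $V_1,V_2,\dots$. For a body of dimension $n$, $V_n$ is the volume, $V_{n-1}$ is half the surface area, and $V_1$ is proportional to the mean width. Let $W$ be a matrix with $k$ rows and independent standard normal entries, and put $\mathbf X_i:=Wx_i$. By a formula of Tsirelson (1985),
\begin{equation}\label{tsirelson}
V_k(\conv\{x_i\})=\frac{(2\pi)^{k/2}}{k!\,\kappa_k}\,\E\vol_k(\conv\{\mathbf X_i\}),
\end{equation}
where $\kappa_k$ is the volume of the unit ball in $\R^k$.

For $k=1$ the expectation is that of the range of a Gaussian vector, and the classical comparison theorems apply to it. Our results give comparisons of the same kind for every $k$. They answer the following questions.

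\begin{ex}\label{ex:diam}\textbf{Simplices of given diameter.}
Which $n$-simplex with all edges of length at most one has the largest $V_k$? The answer is known to be the regular simplex $\Delta_n$ for volume and surface area (see Tanner (1974)), and for mean width by the Sudakov--Fernique inequality. To our knowledge the orders $2\le k\le n-2$ have remained open. We settle all of them, including uniqueness.
\end{ex}

\begin{ex}\label{ex:cross}\textbf{Symmetric polytopes in a ball.}
Which polytope $\conv\{\pm x_1,\dots,\pm x_N\}$ with $|x_i|\le1$ has the largest $V_k$? The regular cross-polytope is optimal for $k=N$ by Hadamard's inequality, and for $k=1$ by \v{S}id\'ak's inequality (see Gluskin (1989)). We show that it is the unique maximizer for every $k$.
\end{ex}

\begin{ex}\label{ex:bm}\textbf{Gaussian paths.}
Among centered Gaussian processes on $[0,1]$ with $\E(X_s-X_t)^2\le|s-t|$, Brownian motion has the largest expected range. If $k$ independent copies are combined into a path in $\R^k$, we show that it also has the convex hull of largest expected volume.
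\end{ex}

\begin{ex}\label{ex:test}\textbf{Testing inequalities.}
For $Z\sim N(\mu,R)$, the likelihood ratio statistic for the hypothesis $\mu\le0$ has a null distribution that depends on all intrinsic volumes of a cone determined by $R$. We show that critical values computed under independence remain valid whenever all correlations are nonnegative.
\end{ex}

Neither of the two classical arguments for Example \ref{ex:diam} covers all orders. For $k=1$ one uses monotonicity in each edge length, and for $k\ge n-1$ one uses only the average squared edge length. The next two examples show where each approach stops.

\begin{ex}\label{ex:obtuse}\textbf{A contraction that increases area.}
Take a triangle in which two sides of length one meet at an obtuse angle. Closing that angle to $\pi/2$ shortens the third side and increases $V_2$.
\end{ex}

\begin{ex}\textbf{Average edge length does not suffice.}
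Place two points at $\pm\sqrt n/2$ on a line, and $n-1$ points at the origin. The mean squared distance is one, and $V_1=\sqrt n$. In contrast, \eqref{tsirelson} gives $V_1(\Delta_n)\le\sqrt{2\pi\log(n+1)}$.
\end{ex}

The appropriate condition for $V_k$ turns out to lie between these two: squared edge lengths should be averaged within each $k$-dimensional face.

\subsection{Contribution and Related Literature}

The inequalities we extend are due to Slepian (1962), \v{S}id\'ak (1967), Sudakov (1971) and Fernique (1975). Alexander (1985) derived monotonicity of mean width under contractions from Schl\"afli's differential formula. Our starting point is the corresponding first-variation formula for $V_k$. Formulas of this kind are known: Cheeger, M\"uller and Schrader (1984) obtained one for the Lipschitz--Killing curvatures of piecewise flat spaces. We include a short derivation of the two versions we need and claim no novelty for them. Our contribution is to find deformations along which that variation has a sign.

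For higher orders, Paouris and Pivovarov (2013) proved that $V_k(AK)\le V_k(K)$ for linear maps with operator norm $\|A\|\le1$. This does not cover Example \ref{ex:diam}, since a linear map can shorten all edges of a simplex and still have norm larger than one. Theorem \ref{thm:main} replaces the operator norm with a mean square over each $k$-face. Mourtada (2023) showed that the Wills functional, which for convex bodies is the sum of the intrinsic volumes, does not increase under nonlinear contractions. That result concerns the image of a set rather than the convex hull of the image.

The proof of our orthogonalization theorem uses Anderson's (1955) inequality under a conditional law, as in Jogdeo's (1970) proof of \v{S}id\'ak's theorem. The additional step is to apply it on every face with determinantal weights, which leaves a remainder that is a sum of Gram determinants.

For simplices contained in a ball, Mulgund (2026a,b) recently proved that the regular simplex maximizes mean width; see also Jin, Li, Tan and Wang (2026). We do not settle that problem for higher orders, but Section \ref{sec:ball} shows that the regular simplex is optimal up to a factor $\sqrt e$ for all $k$ and $n$.

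\subsection{Notation and Overview}

For a polytope or polyhedral cone $P$, we let $\F_k(P)$ be its set of $k$-dimensional faces. The linear space parallel to a face $F$ is $L_F$, and $\Pi_F$ is the orthogonal projection onto $L_F$. For a cone $C$, the solid angle $\beta(C)$ is its standard Gaussian measure within its own linear span, with $\beta(\{0\})=1$. The external angle is $\gamma(F,P):=\beta(N(F,P))$, where $N(F,P)$ is the normal cone of $P$ at $F$. External angles are strictly positive. A prime on a vector or matrix denotes transposition.

Section 2 represents intrinsic volumes and their derivatives as sums over faces, and Section 3 describes the interpolation. The main results are stated in Section 4 and extended in Section 5. Proofs are collected in Appendix B.

\section{Representation}

The intrinsic volumes of a polytope are given by
\begin{equation}\label{faces}
V_k(P)=\sum_{F\in\F_k(P)}\vol_k(F)\,\gamma(F,P).
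\end{equation}
They are homogeneous of degree $k$, continuous in the Hausdorff metric, and independent of the ambient dimension (Schneider (2014), Chapter 4). For a polyhedral cone, the conic intrinsic volumes and their half-tail sums are
\[
v_k(C):=\sum_{F\in\F_k(C)}\beta(F)\,\gamma(F,C),\qquad h_k(C):=\sum_{j\ge0}v_{k+2j}(C).
\]
The difficulty with intermediate orders is that external angles are not explicit. However, their derivatives cancel from the first variation.

\begin{lem}\label{lem:var}\textbf{(First Variation)}
Let $M_s$ be a smooth family of invertible $n\times n$ matrices, write $K_s:=M_sK$ for any set $K$, and let $1\le k\le n$. Then (a) for a polytope $P\subset\R^n$ with nonempty interior,
\[
\frac{d}{ds}V_k(P_s)=\sum_{F\in\F_k(P)}\gamma(F_s,P_s)\,\frac{d}{ds}\vol_k(F_s).
\]
(b) For a pointed polyhedral cone $C\subset\R^n$ with nonempty interior,
\[
\frac{d}{ds}h_k(C_s)=\sum_{F\in\F_k(C)}\gamma(F_s,C_s)\,\frac{d}{ds}\beta(F_s).
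\]
\end{lem}

We measure the effect of a linear map $A$ on a $k$-face $F$ by the \emph{mean squared stretch}
\[
\tau_F(A):=\frac1k\tr(A'A\,\Pi_F).
\]
For a simplex this can be read off from edge lengths. Suppose $F$ has affinely independent vertices $y_0,\dots,y_k$. Let $b_0,\dots,b_k$ be its barycentric coordinates, with gradients taken in $L_F$, and define the edge weights
\[
q_{ij}:=-\langle\nabla b_i,\nabla b_j\rangle,\qquad i\ne j.
\]
We call $F$ \emph{nonobtuse} if all $q_{ij}\ge0$. Every segment is nonobtuse. For $k\ge2$ the gradients are inner facet normals, so the condition says that no dihedral angle exceeds $\pi/2$. The following facts are classical (see Fiedler (2011)).

\begin{lem}\label{lem:edge}
(a) $\Pi_F=\sum_{i<j}q_{ij}(y_i-y_j)(y_i-y_j)'$. In particular,
\begin{equation}\label{edge}
\tau_F(A)=\frac1k\sum_{i<j}q_{ij}|Ay_i-Ay_j|^2\qquad\text{and}\qquad\frac1k\sum_{i<j}q_{ij}|y_i-y_j|^2=1.
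\end{equation}
(b) Every face of a nonobtuse simplex is nonobtuse.
\end{lem}

For a regular simplex with unit edges the weights are equal, so $\tau_F(A)$ is the mean squared edge length of the image of $F$. To compare a finite set $Y$ with its contractions, we will use the following condition.

\begin{ass}\label{ass:nonobtuse}\textbf{(Nonobtuse of Order $k$)}
Any $k+1$ points of $Y$ are affinely independent and span a nonobtuse simplex.
\end{ass}

For $k=1$ this is no restriction. For $k=2$ it says that squared distances satisfy the triangle inequality.

\section{Interpolation Procedure}

To compare a polytope $P\subset\R^n$ with a linear image $AP$, we interpolate between the two inner products, as is customary for Gaussian comparisons:
\begin{itemize}
\item[(a)] For $s\in[0,1]$, let $M_s:=((1-s)A'A+sI)^{1/2}$ and $P_s:=M_sP$. Then $P_0$ is congruent to $AP$, and $P_1=P$. The family $M_s$ is continuous on $[0,1]$, and smooth and invertible on $(0,1]$.
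\item[(b)] For a face $F\in\F_k(P)$, let $\lambda_1,\dots,\lambda_k\ge0$ be the eigenvalues of the quadratic form $|Av|^2$ on $L_F$. Their mean is $\tau_F(A)$, and
\[
\vol_k(F_s)=\vol_k(F)\prod_{j=1}^k\big((1-s)\lambda_j+s\big)^{1/2}.
\]
\item[(c)] Differentiate the face volumes and sum them using Lemma \ref{lem:var}.
\end{itemize}
The sign in the last step comes from the identity
\begin{equation}\label{logdet}
\frac{d}{ds}\sum_{j=1}^k\log\big((1-s)\lambda_j+s\big)
=\sum_{j=1}^k(1-\lambda_j)+(1-s)\sum_{j=1}^k\frac{(1-\lambda_j)^2}{(1-s)\lambda_j+s}.
\end{equation}
To check it, put $m_j:=(1-s)\lambda_j+s$. The left side is $\sum_j(1-\lambda_j)/m_j$, and $1/m_j=1+(1-s)(1-\lambda_j)/m_j$.

Hence a face with $\tau_F(A)\le1$ has nondecreasing volume along the whole path, even if it becomes obtuse on the way. In Example \ref{ex:cross} some faces do lose volume, and their loss has to be offset against the gains of other faces.

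\section{Theoretical Properties}

\subsection{Contractions}

We begin with a bound for arbitrary linear images.

\begin{thm}\label{thm:main}\textbf{(Mean Square Comparison)}
Let $P\subset\R^n$ be a polytope with nonempty interior, let $A:\R^n\to\R^m$ be linear, and let $1\le k\le n$. With $\tau:=\max_{F\in\F_k(P)}\tau_F(A)$,
\[
V_k(AP)\le\tau^{k/2}\,V_k(P).
\]
Equality holds if and only if $|Av|^2=\tau|v|^2$ for all $v\in L_F$ and all $F\in\F_k(P)$.
\end{thm}

For $k=n$ this is the inequality of arithmetic and geometric means for the eigenvalues of $A'A$. For $k=1$ and a simplex $P$, it is the Sudakov--Fernique inequality. Taking $P$ to be the regular simplex $\Delta_n$ with unit edges answers the question in Example \ref{ex:diam}.

\begin{thm}\label{thm:diam}\textbf{(Isodiametric Inequality for Simplices)}
Let $x_0,\dots,x_n$ be points of a Euclidean space with $|x_i-x_j|\le1$ for all $i,j$. Then for each $1\le k\le n$,
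\[
V_k(\conv\{x_0,\dots,x_n\})\le V_k(\Delta_n),
\]
with equality if and only if $|x_i-x_j|=1$ for all $i\ne j$. For a given $k$, the same conclusion holds if only the mean squared distance among any $k+1$ of the points is at most one.
\end{thm}

We can also say exactly when the Sudakov--Fernique inequality extends to order $k$. Example \ref{ex:obtuse} and its higher-dimensional analogs, including degenerate simplices, are the only obstructions.

\begin{thm}\label{thm:sf}\textbf{(Sudakov--Fernique Inequality of Order $k$)}
Let $Y$ be a finite subset of a Euclidean space. Then Assumption \ref{ass:nonobtuse} holds if and only if
\[
V_k(\conv f(Z))\le V_k(\conv Z)
\]
for every nonempty $Z\subset Y$ and every $1$-Lipschitz map $f$ from $Z$ to a Euclidean space.
\end{thm}

In view of Lemma \ref{lem:edge}(b), if no contraction of the vertices of a simplex increases its volume, then no contraction increases any of its intrinsic volumes.

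\subsection{Orthogonalization}

We next turn to symmetric hulls, where no restriction on angles is needed. Let $e_1,\dots,e_N$ be the standard basis of $\R^N$.

\begin{thm}\label{thm:sidak}\textbf{(\v{S}id\'ak--Hadamard Inequality of Order $k$)}
For nonzero vectors $x_1,\dots,x_N$ in a Euclidean space and each $1\le k\le N$,
\[
V_k(\conv\{\pm x_1,\dots,\pm x_N\})\le V_k(\conv\{\pm|x_1|e_1,\dots,\pm|x_N|e_N\}).
\]
Equality holds if and only if the vectors are pairwise orthogonal. Consequently, among vectors with $|x_i|\le1$ the left side is maximized exactly by orthonormal systems.
\end{thm}

\section{Extensions}

This section translates the results into statements about Gaussian processes, develops their counterpart for cones, and closes with a bound for simplices in a ball.

\subsection{Convex Hulls of Gaussian Processes}

For a centered Gaussian process $(X_t)$, let $\mathbf X_t\in\R^k$ have independent copies of $X_t$ as its coordinates. Regarding random variables as points of $L^2$, we can apply Assumption \ref{ass:nonobtuse} to a process $(Y_t)$.

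For $k+1$ indices, the matrix $(\langle\nabla b_i,\nabla b_j\rangle)_{i,j\ge1}$ is the inverse covariance matrix of $(Y_i-Y_0)_{i\ge1}$. The increments therefore have density proportional to $\exp\{-\frac12\sum_{i<j}q_{ij}(y_i-y_j)^2\}$. By Lemma \ref{lem:edge}(b), the assumption holds for all $k$ when $Y$ is the Gaussian free field on a finite connected graph with nonnegative weights. Brownian motion at finitely many times is the case of a path.

\begin{cor}\label{cor:gauss}
Let $(X_t)_{t\in T}$ and $(Y_t)_{t\in T}$ be centered Gaussian processes.

(a) If $T$ is finite, $Y$ satisfies Assumption \ref{ass:nonobtuse}, and $\E(X_s-X_t)^2\le\E(Y_s-Y_t)^2$ for all $s,t$, then $\E\vol_k(\conv\{\mathbf X_t\})\le\E\vol_k(\conv\{\mathbf Y_t\})$.

(b) If $T$ is finite and the $Y_t$ are independent with $\E Y_t^2=\E X_t^2$, then
\[
\E\vol_k(\conv\{\pm\mathbf X_t\})\le\E\vol_k(\conv\{\pm\mathbf Y_t\}).
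\]

(c) If $T=[0,1]$ and $X$ has continuous paths with $\E(X_s-X_t)^2\le|s-t|$, then
\[
\E\vol_k(\conv\{\mathbf X_t\})\le\frac{(\pi/2)^{k/2}}{\Gamma(1+k/2)^2},
\]
with equality for Brownian motion.
\end{cor}

The value for Brownian motion in (c) is due to Gao and Vitale (2001) and Eldan (2014). The new assertion is that it is the maximum.

\subsection{Cones and Spherical Simplices}

For an $N\times N$ correlation matrix $R$, let $C_R:=R^{1/2}\R_+^N$ be the cone generated by unit vectors with Gram matrix $R$. We write $R_S$ for the principal submatrix indexed by $S$.

\begin{thm}\label{thm:slepian}\textbf{(Slepian Inequality of Order $k$)}
Let $R$ and $G$ be correlation matrices such that $G$ is invertible and $R_{ij}\ge G_{ij}$ for all $i,j$. Let $2\le k\le N$. If $k\ge3$, suppose that $G_S^{-1}$ has nonpositive off-diagonal entries whenever $|S|=k$. Then
\[
h_k(C_R)\le h_k(C_G),
\]
with equality only if $R=G$.
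\end{thm}

To state its consequences, let $\mathbf X_1,\dots,\mathbf X_N\in\R^d$ be the columns of a matrix with $d$ independent $N(0,R)$ rows. For $Z\sim N(\mu,R)$, define
\[
LR:=\sup_{\lambda\ge0}\,(2\lambda'Z-\lambda'R\lambda).
\]
For invertible $R$ this equals $\min_{m\le0}(Z-m)'R^{-1}(Z-m)$, the statistic of Example \ref{ex:test}.

\begin{cor}\label{cor:cone}
Let $R$ and $G$ be correlation matrices such that $R\ge G$ entrywise, $G$ is invertible, and $G^{-1}$ has nonpositive off-diagonal entries. Then (a) for $1\le d<N$, the probability $\PP(0\in\conv\{\mathbf X_1,\dots,\mathbf X_N\})$ is no larger under $R$ than under $G$. (b) For all $\mu\le0$ and $c\ge0$,
\[
\PP(LR>c)\le\sum_{j=0}^Nv_j(C_G)\,\PP(\chi_j^2>c).
\]
(c) Among spherical simplices with $N$ vertices and diameter at most $D\in(0,\pi/2]$, the regular one with edge length $D$ uniquely maximizes each spherical quermassintegral $h_2,\dots,h_N$.
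\end{cor}

For $G=I$, the bound in (a) is Wendel's (1962) value $1-2^{1-N}\sum_{j<d}\binom{N-1}{j}$, and the weights in (b) are $2^{-N}\binom Nj$. Both bounds then hold for every $R$ with nonnegative entries. Robertson and Wright (1982) obtained the binomial bound for the cone of monotone sequences with arbitrary weights.

\subsection{Simplices in a Ball}\label{sec:ball}

If the points are confined to a ball instead of having bounded diameter, some faces may be larger than those of the regular inscribed simplex. Our comparison then loses a factor, which is bounded uniformly in the order and the dimension.

\begin{cor}\label{cor:ball}
Let $T$ be a simplex in the unit ball of $\R^n$, and let $T_n$ be the regular inscribed simplex. For $1\le k\le n$,
\[
V_k(T)\le\left(\frac{1+1/k}{1+1/n}\right)^{k/2}V_k(T_n)<\sqrt e\;V_k(T_n).
\]
\end{cor}

\appendix

\section{Results Used from the Literature}

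\subsection*{Schl\"afli's formula}
Let $K$ be a polytope or a pointed polyhedral cone of dimension $m\ge2$, and let $K_s$ be its image under a smooth family of injective linear maps. Write $\alpha(F,K)$ for the interior dihedral angle of $K_s$ at the image of $F\in\F_{m-2}(K)$. Suppressing $s$ and denoting its derivative by a dot, we have
\begin{align}
\sum_{F\in\F_{m-2}(K)}\vol_{m-2}(F)\,\dot\alpha(F,K)&=0&&\text{for polytopes},\label{schE}\\
\frac1{2\pi}\sum_{F\in\F_{m-2}(K)}\beta(F)\,\dot\alpha(F,K)&=\dot\beta(K)&&\text{for cones}.\label{schS}
\end{align}
These are the Euclidean and spherical cases of Schl\"afli's formula (Milnor (1994)), with spherical volumes normalized to be probabilities. For $m=2$, \eqref{schS} is the derivative of $\beta=\alpha/2\pi$.

\subsection*{Conic intrinsic volumes}
We use three facts about a polyhedral cone $C\subset\R^N$ that is not a subspace; see Schneider and Weil (2008), Section 6.5, and Amelunxen, Lotz, McCoy and Tropp (2014).
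\begin{itemize}
\item[(C1)] Each $v_k(C)$ is continuous with respect to Hausdorff convergence of the intersection of $C$ with the unit sphere.
\item[(C2)] A uniformly random subspace of codimension $d$, $1\le d<N$, meets $C\setminus\{0\}$ with probability $2h_{d+1}(C)$.
\item[(C3)] The squared length of the metric projection of a standard Gaussian vector onto $C$ has the mixture distribution $\sum_jv_j(C)\chi_j^2$.
\end{itemize}

\subsection*{Log-concavity}
If $\xi$ is a centered Gaussian vector and $B$ is convex, then $m\mapsto\PP(\xi+m\in B)$ is log-concave (Pr\'ekopa (1973)). If $B=-B$ this function is also even, which gives Anderson's inequality.

\section{Proofs}

\subsection*{Proof of Lemma \ref{lem:var}}

Let $K$ stand for $P_s$ or $C_s$, and let $F$ be one of its $k$-faces. We first show that
\begin{equation}\label{extangle}
\dot\gamma(F,K)=-\frac1{2\pi}\sum_{H\in\F_{k+2}(K),\ H\supset F}\gamma(H,K)\,\dot\alpha(F,H).
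\end{equation}
If $n-k\le1$, the external angle is constant and the sum is empty. Otherwise $N(F,K)$ is a pointed cone of dimension $n-k\ge2$. It is the image of a fixed cone under $(M_s')^{-1}$, so \eqref{schS} applies to it. Its faces of codimension two are the cones $N(H,K)$ with $H$ as in \eqref{extangle}, and their solid angles are $\gamma(H,K)$.

Fix such an $H$, and let $F_1,F_2$ be the two facets of $H$ that contain $F$. Let $\nu_i\in L_{F_i}\cap L_F^\perp$ be the unit vector pointing from $F$ into $F_i$. The angle between $\nu_1$ and $\nu_2$ is $\alpha(F,H)$. The two facets of $N(F,K)$ that meet in $N(H,K)$ are $N(F_1,K)$ and $N(F_2,K)$, and their outer unit normals within $L_F^\perp$ are $\nu_1$ and $\nu_2$. The dihedral angle of $N(F,K)$ at $N(H,K)$ is therefore $\pi-\alpha(F,H)$. This proves \eqref{extangle}.

For part (a), multiply \eqref{extangle} by $\vol_k(F)$, sum over $F$, and exchange the sums:
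\[
\sum_{F\in\F_k(K)}\vol_k(F)\,\dot\gamma(F,K)
=-\frac1{2\pi}\sum_{H\in\F_{k+2}(K)}\gamma(H,K)\sum_{F\in\F_k(H)}\vol_k(F)\,\dot\alpha(F,H).
\]
Each inner sum vanishes by \eqref{schE}. Differentiating \eqref{faces} now gives (a).

For part (b), put $D_j:=\sum_{F\in\F_j(K)}\gamma(F,K)\dot\beta(F)$, with $D_j=0$ for $j>n$. The same exchange of sums, followed by \eqref{schS} for each $H$, gives $\sum_{F\in\F_k(K)}\beta(F)\dot\gamma(F,K)=-D_{k+2}$. Hence $\dot v_k=D_k-D_{k+2}$, and the sum defining $\dot h_k$ telescopes to $D_k$.\qed

\subsection*{Proof of Lemma \ref{lem:edge}}

On the affine hull of $F$ we have $\sum_ib_i(y)=1$ and $\sum_ib_i(y)y_i=y$. Differentiating gives $\sum_i\nabla b_i=0$ and $\sum_iy_i(\nabla b_i)'=\Pi_F$. Therefore
\begin{align*}
\sum_{i<j}q_{ij}(y_i-y_j)(y_i-y_j)'
&=-\frac12\sum_{i,j}\langle\nabla b_i,\nabla b_j\rangle(y_i-y_j)(y_i-y_j)'\\
&=\sum_{i,j}\langle\nabla b_i,\nabla b_j\rangle\,y_iy_j'=\Pi_F\Pi_F'=\Pi_F.
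\end{align*}
Taking traces against $A'A$ and against $I$ gives \eqref{edge}.

For (b), the barycentric gradients of the facet $\{b_l=0\}$ are the projections of the $\nabla b_i$, $i\ne l$, orthogonal to $\nabla b_l$. Its edge weights are thus $q_{ij}+q_{il}q_{jl}/|\nabla b_l|^2\ge0$. Induction covers all faces.\qed

\subsection*{Proof of Theorem \ref{thm:main}}

If $\tau=0$, then $A$ annihilates all edge directions of $P$. These span $\R^n$, so $A=0$ and the claim is trivial. Otherwise we may assume $\tau=1$ by homogeneity.

Let $P_s$ be as in Section 3, and let $\lambda_{F,1},\dots,\lambda_{F,k}$ be the eigenvalues belonging to $F$. By Lemma \ref{lem:var}(a) and \eqref{logdet}, for $0<s<1$,
\[
\frac{d}{ds}V_k(P_s)=\frac12\sum_{F\in\F_k(P)}\gamma(F_s,P_s)\vol_k(F_s)
\left\{k\big(1-\tau_F(A)\big)+(1-s)\sum_{j=1}^k\frac{(1-\lambda_{F,j})^2}{(1-s)\lambda_{F,j}+s}\right\}.
\]
Every term is nonnegative. Since $V_k(P_s)$ is continuous on $[0,1]$, we obtain $V_k(AP)=V_k(P_0)\le V_k(P_1)=V_k(P)$. If all $\lambda_{F,j}$ equal one, the derivative vanishes identically. If one of them differs from one, the derivative is positive on all of $(0,1)$. This gives the equality case.\qed

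\subsection*{Proof of Theorem \ref{thm:diam}}

Let $A$ be the linear part of the affine map that sends the vertices of $\Delta_n$ to $x_0,\dots,x_n$. Then $\conv\{x_i\}$ is a translate of $A\Delta_n$. The edge weights of a $k$-face $F$ of $\Delta_n$ are equal by symmetry. By \eqref{edge}, $\tau_F(A)$ is therefore the mean of $|x_i-x_j|^2$ over the edges of $F$, so $\tau\le1$. Theorem \ref{thm:main} gives the inequality.

Equality forces $\tau=1$ and makes $A$ an isometry on each $k$-face. Every edge lies in such a face, so all distances equal one. The converse is immediate.\qed

\subsection*{Proof of Theorem \ref{thm:sf}}

Suppose that Assumption \ref{ass:nonobtuse} holds. Write $Z=\{y_0,\dots,y_n\}$ and $x_i:=f(y_i)$. If $n<k$, both sides are zero, so let $n\ge k$. For $\delta>0$ and orthonormal $e_0,\dots,e_n$, the points $y_i^\delta:=(y_i,\delta e_i)$ are affinely independent. Applying Theorem \ref{thm:main} and \eqref{edge} to the affine map $y_i^\delta\mapsto x_i$, we obtain
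\[
V_k(\conv\{x_i\})\le\Bigg(\max_{|S|=k+1}\frac1k\sum_{i<j,\ i,j\in S}q_{ij}^{S,\delta}|x_i-x_j|^2\Bigg)^{k/2}V_k(\conv\{y_i^\delta\}),
\]
where $q^{S,\delta}_{ij}$ are the edge weights of the simplex $\conv\{y_i^\delta:i\in S\}$. Each $\{y_i:i\in S\}$ is affinely independent, so as $\delta\to0$ these converge to its edge weights $q_{ij}^S\ge0$. Since $|x_i-x_j|\le|y_i-y_j|$, the second identity in \eqref{edge} shows that the limit of the maximum is at most one. Continuity of $V_k$ completes this direction.

Conversely, suppose that $Z=\{y_0,\dots,y_k\}\subset Y$ violates the assumption. If $Z$ is affinely dependent, then $V_k(\conv Z)=0$. A bijection onto the vertices of a sufficiently small regular $k$-simplex is $1$-Lipschitz and increases $V_k$.

Otherwise $q_{ij}<0$ for some $i\ne j$. On the linear space parallel to $Z$, let
\[
B:=\tfrac12\big(\nabla b_i(\nabla b_j)'+\nabla b_j(\nabla b_i)'\big),\qquad A:=(I+\delta B)^{1/2}
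\]
for small $\delta>0$. The quantity $(y_l-y_m)'B(y_l-y_m)$ equals $-1$ if $\{l,m\}=\{i,j\}$, and zero otherwise. Hence $A$ shortens one edge and preserves the others. But $\det(I+\delta B)=1-\delta q_{ij}+O(\delta^2)>1$, so $A$ increases the volume.\qed

\subsection*{Proof of Theorem \ref{thm:sidak}}

Let $\Sigma$ be the Gram matrix of $x_1,\dots,x_N$, and let $D$ be the diagonal matrix with entries $d_l:=|x_l|^2$. For $k=N$ the claim is Hadamard's inequality $\det\Sigma\le\det D$, together with its equality case. We therefore assume $k\le N-1$.

Put $G:=(1-s)\Sigma+sD$, let $u_1,\dots,u_N$ be the columns of $G^{1/2}$, and let $P_s:=\conv\{\pm u_i\}$. Up to congruence, $P_0$ and $P_1$ are the two polytopes in the theorem, and $V_k(P_s)$ is continuous on $[0,1]$. Fix $s\in(0,1)$. Then $G$ is positive definite, $G_{ll}=d_l$, and $(1-s)\dot G=D-G$. It suffices to show that $\frac{d}{ds}V_k(P_s)\ge0$, with strict inequality when $\Sigma\ne D$.

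\medskip\noindent\emph{Step 1: faces and external angles.}
Let $g$ be standard Gaussian in $\R^N$ and $X_i:=\langle g,u_i\rangle$. For an index set $S$ and signs $\eps\in\{\pm1\}^S$, let $f_S$ be the density of $X_S$, and define
\begin{gather*}
p_S(x,t):=\PP(|X_l|\le t\text{ for all }l\notin S\mid X_S=x),\\
J(S,\eps):=\int_0^\infty f_S(t\eps)\,p_S(t\eps,t)\,dt.
\end{gather*}
The $k$-faces of $P_s$ are $F=\conv\{\eps_iu_i:i\in S\}$ with $|S|=k+1$. For such a face, write
\[
Q:=G_S^{-1},\qquad z:=Q\eps,\qquad a:=\eps'Q\eps.
\]
The vector $\zeta:=\sum_{i\in S}z_iu_i$ satisfies $\langle\zeta,\eps_iu_i\rangle=1$ for $i\in S$, and $|\zeta|^2=a$. The affine hull of $F$ is thus at distance $a^{-1/2}$ from the origin. Since $\conv(\{0\}\cup F)$ has volume $(\det G_S)^{1/2}/(k+1)!$, we get
\[
\vol_k(F)=(a\det G_S)^{1/2}/k!.
\]

The normal cone at $F$ consists of those $g$ for which $X_S=t\eps$ for some $t\ge0$ and $|X_l|\le t$ for all $l\notin S$. A standard Gaussian vector in its span $L_F^\perp$ has the form $T\zeta+g^\perp$. Here $T\sim N(0,1/a)$, and $g^\perp$ is an independent standard Gaussian vector in the orthogonal complement of $\{u_i:i\in S\}$. Using $f_S(t\eps)=(2\pi)^{-(k+1)/2}(\det G_S)^{-1/2}e^{-at^2/2}$, we find
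\[
\gamma(F,P_s)=\int_0^\infty\sqrt{\frac a{2\pi}}\,e^{-at^2/2}\,p_S(t\eps,t)\,dt=(2\pi)^{k/2}(a\det G_S)^{1/2}J(S,\eps).
\]

From $(1-s)\dot G=D-G$ we also have
\[
(1-s)\frac{d}{ds}\log\det G_S=\sum_{l\in S}d_lQ_{ll}-(k+1),\qquad(1-s)\dot a=a-\sum_{l\in S}d_lz_l^2.
\]
Lemma \ref{lem:var}(a) now gives
\begin{equation}\label{crossder}
(1-s)\frac{d}{ds}V_k(P_s)=\frac{(2\pi)^{k/2}}{2\,k!}\sum_{|S|=k+1}\sum_\eps J(S,\eps)\det G_S
\Big\{\sum_{l\in S}d_l(aQ_{ll}-z_l^2)-ka\Big\}.
\end{equation}

\medskip\noindent\emph{Step 2: a bound for each face.}
For $l\in S$, the vectors $\eps$, $e_l$ and $G_Se_l$ in $\R^S$ have a nonnegative Gram determinant with respect to the inner product defined by $Q$:
\[
0\le\det\begin{pmatrix}a&z_l&\eps_l\\ z_l&Q_{ll}&1\\ \eps_l&1&d_l\end{pmatrix}
=d_l(aQ_{ll}-z_l^2)-a-Q_{ll}+2\eps_lz_l.
\]
Summing over the $k+1$ indices and using $\sum_l\eps_lz_l=a$, we obtain
\begin{equation}\label{gram}
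\sum_{l\in S}d_l(aQ_{ll}-z_l^2)-ka\ \ge\ \tr Q-a.
\end{equation}

\medskip\noindent\emph{Step 3: cancellation across faces.}
We claim that
\begin{equation}\label{anderson}
\sum_{|S|=k+1}\sum_\eps J(S,\eps)\det G_S\,(\tr Q-a)\ge0.
\end{equation}
Fix an index set $U$ of size $k$, signs $\sigma\in\{\pm1\}^U$, and $t>0$. Given $X_U=\theta t\sigma$, the remaining coordinates are Gaussian with mean $\theta t\mu$, where $\mu_l:=G_{lU}G_U^{-1}\sigma$. Their covariance matrix is nonsingular and does not depend on $\theta$. Thus $\psi(\theta):=p_U(\theta t\sigma,t)$ is positive, even and log-concave, and $\psi'(1)\le0$.

Differentiating the probability of the cube $[-t,t]^{N-k}$ with respect to the mean gives
\[
-\frac{f_U(t\sigma)}{t}\,\psi'(1)=\sum_{l\notin U}\sum_{\eps_l=\pm1}\eps_l\mu_l\,f_S(t\eps)\,p_S(t\eps,t),
\]
where in each term $S=U\cup\{l\}$, and $\eps$ extends $\sigma$ by $\eps_l$. In terms of $Q=G_S^{-1}$ we have $\mu_l=-\sum_{i\in U}Q_{li}\eps_i/Q_{ll}$ and $\det G_U=Q_{ll}\det G_S$. Hence
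\[
\eps_l\mu_l\det G_U=(Q_{ll}-\eps_lz_l)\det G_S.
\]
Multiplying by $\det G_U$ and integrating over $t$, we conclude that
\begin{equation}\label{oneface}
\sum_{l\notin U}\sum_{\eps_l=\pm1}J(S,\eps)\det G_S\,(Q_{ll}-\eps_lz_l)\ge0.
\end{equation}
Now sum over $U$ and $\sigma$. Each pair $(S,\eps)$ occurs once for every $l\in S$, and $\sum_{l\in S}(Q_{ll}-\eps_lz_l)=\tr Q-a$. This proves \eqref{anderson}. Together, \eqref{crossder}, \eqref{gram} and \eqref{anderson} show that $V_k(P_s)$ is nondecreasing.

\medskip\noindent\emph{Step 4: equality.}
If $\Sigma\ne D$, then $G_{il}\ne0$ for some $i\ne l$. Since $k\le N-1$, we can choose $U$ of size $k$ that contains $i$ but not $l$. Then $G_{lU}G_U^{-1}\ne0$, so $\mu_l\ne0$ for some $\sigma$. For that choice and every $t>0$, the function $\psi$ is real analytic and tends to zero as $\theta\to\infty$. If $\psi'(1)=0$, the even concave function $\log\psi$ would be constant on $[-1,1]$, and hence everywhere, which is impossible. So \eqref{oneface} is strict, and $\frac{d}{ds}V_k(P_s)>0$ on $(0,1)$.

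For the last assertion, let $|x_i|\le1$. The inequality extends to zero vectors by continuity. Its right side is $V_k(AP)$, where $P=\conv\{\pm e_i\}$ and $A$ is diagonal with entries $|x_i|$. By Theorem \ref{thm:main} this is at most $V_k(P)$. Equality requires $A$ to preserve all edge lengths, which forces $|x_i|=1$ for all $i$. The equality case above then gives orthogonality.\qed

\subsection*{Proof of Corollary \ref{cor:gauss}}

Parts (a) and (b) are Theorems \ref{thm:sf} and \ref{thm:sidak}, applied in $L^2$ and combined with \eqref{tsirelson}. In (b), variables with zero variance can be discarded.

For (c), let $Y$ be Brownian motion. Its increments at times $t_0<\dots<t_k$ are independent, so $q_{i-1,i}=1/(t_i-t_{i-1})$ and all other edge weights vanish. Thus (a) applies on each dyadic grid. As the grid is refined, the volumes increase to those of the convex hulls of the continuous paths. Monotone convergence and the known value for Brownian motion finish the proof.\qed

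\subsection*{Proof of Theorem \ref{thm:slepian}}

Let $G(s):=(1-s)R+sG$ and $C_s:=G(s)^{1/2}\R_+^N$. The matrix $G(s)$ is positive definite for $s>0$. For nonzero $\lambda\ge0$ and all $s\in[0,1]$,
\begin{equation}\label{pointed}
\lambda'G(s)\lambda\ge\lambda'G\lambda>0.
\end{equation}
Hence the unit vector in the direction of $G(s)^{1/2}\lambda$ is jointly continuous in $s\in[0,1]$ and in $\lambda$ on the unit simplex. By (C1), $h_k(C_s)$ is continuous on $[0,1]$.

The $k$-faces of $C_s$ are indexed by the sets $S$ of size $k$. By Lemma \ref{lem:var}(b), it suffices to show that the solid angle $\beta_S(s)$ of each face has a nonnegative derivative on $(0,1)$, which is positive if $R_S\ne G_S$. For $k=2$ this follows from $\beta_{\{i,j\}}(s)=\arccos(G(s)_{ij})/2\pi$.

For $k\ge3$, a change of variables gives
\[
\beta_S(s)=(2\pi)^{-k/2}\,\big(\det G(s)_S\big)^{1/2}\int_{\R_+^S}\exp\Big\{-\frac12\lambda'G(s)_S\lambda\Big\}\,d\lambda.
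\]
The derivative of the exponent is $\frac12\lambda'(R_S-G_S)\lambda\ge0$. So the integral has a nonnegative derivative, which is positive if $R_S\ne G_S$.

Next, $\det G(s)_S=\det G_S\prod_j((1-s)\rho_j+s)$, where $\rho_j\ge0$ are the eigenvalues of $G_S^{-1}R_S$. Since $R$ and $G$ have the same diagonal,
\[
\sum_{j=1}^k\rho_j=k+\sum_{i\ne j,\ i,j\in S}(G_S^{-1})_{ij}(R_{ij}-G_{ij})\le k.
\]
By \eqref{logdet}, the determinant also has a nonnegative derivative.\qed

\subsection*{Proof of Corollary \ref{cor:cone}}

If $Q=G^{-1}$, deleting index $l$ from $G$ gives a matrix whose inverse has entries $Q_{ij}-Q_{il}Q_{jl}/Q_{ll}$. Nonpositive off-diagonal entries are preserved, so Theorem \ref{thm:slepian} applies for every $k\ge2$. Moreover $h_1(C_R)=h_1(C_G)$ by Lemma \ref{lem:var}(b), because every ray has solid angle $1/2$.

For (a), write $\mathbf X_i=WR^{1/2}e_i$ with $W$ a standard Gaussian $d\times N$ matrix. By \eqref{pointed}, the origin lies in $\conv\{\mathbf X_i\}$ if and only if $\ker W$ meets $C_R\setminus\{0\}$. By (C2), this has probability $2h_{d+1}(C_R)\le2h_{d+1}(C_G)$.

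For (b), $LR$ is nondecreasing in each coordinate of $Z$, so we may take $\mu=0$ and $Z=R^{1/2}g$. Then $LR=\sup_{x\in C_R}(2\langle x,g\rangle-|x|^2)$, which is the squared length of the projection of $g$ onto $C_R$. By (C3), it is chi-squared with a random number $J$ of degrees of freedom, where $\PP(J\ge k)=h_k(C_R)+h_{k+1}(C_R)$ for $k\ge1$. Thus $J$ is stochastically smaller under $R$ than under $G$. The claim follows because $\PP(\chi_j^2>c)$ is nondecreasing in $j$.

For (c), let $R$ be the Gram matrix of the vertices, and let $G$ have all off-diagonal entries equal to $\rho:=\cos D\in[0,1)$. Then $R\ge G$, and the off-diagonal entries of $G^{-1}$ equal $-\rho/\{(1-\rho)(1+(N-1)\rho)\}\le0$. Theorem \ref{thm:slepian} gives the inequality and uniqueness.\qed

\subsection*{Proof of Corollary \ref{cor:ball}}

Any $k+1$ points in the unit ball satisfy
\[
\sum_{i<j}|x_i-x_j|^2=(k+1)\sum_i|x_i|^2-\Big|\sum_ix_i\Big|^2\le(k+1)^2.
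\]
Their mean squared distance is therefore at most $2(1+1/k)$. The squared edge length of $T_n$ is $2(1+1/n)$. Rescaling and applying the last statement of Theorem \ref{thm:diam} gives the first inequality, and $(1+1/k)^k<e$ gives the second.\qed

\end{document}
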